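# Higher torsion as a sum of polylogarithms of Bruhat numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pushkar and Tyomkin attached a number to each bar in the barcode of a strong Morse function and identified the alternating product of these Bruhat numbers with Reidemeister torsion. We prove the counterpart of this theorem for families, in all degrees. Consider a smooth bundle over a $2k$-dimensional base, with rank one coefficients of finite monodromy. Its Igusa–Klein torsion is a finite sum over the vertices of the Cerf diagram of a generic framed function. A vertex contributes one value of the Grassmannian polylogarithm of weight $k+1$, taken at a subspace whose Plücker coordinates are signed products of Bruhat numbers.

As a consequence we obtain a Morse inequality for families: the number of vertices is at least the torsion divided by a constant depending only on $k$.

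## Introduction

*0.1. The context.* A Morse function is strong when no two of its critical points lie on one level. Over a field, Barannikov [Bar] divided the critical points of such a function into pairs and unpaired points. The pairs are the bars of its barcode. Pushkar and Tyomkin [PT] put a non-zero number on each pair, its Bruhat number. They proved that for an acyclic local system the alternating product of these numbers is the Reidemeister torsion, and they followed the numbers along paths of functions.

Reidemeister torsion is the first member of a sequence. A smooth bundle over $B$ has higher torsion classes $\tau_k\in H^{2k}(B;\mathbb R)$, which come from $K_{2k+1}(\mathbb C)$ and can distinguish smooth bundles that are topologically the same. Igusa and Klein [IK, I02] build them from a fibrewise function together with its handle slides and all higher homotopies between handle slides. Barcodes and Bruhat numbers do not change under handle slides, so they seem to forget exactly this information. We show that they nevertheless determine $\tau_k$, by an explicit local formula.

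*0.2. Vertices of a Cerf diagram.* Fix $k\ge1$ and a closed oriented manifold $B$ of dimension $2k$. Let $E\to B$ be a smooth bundle of compact cobordisms $(E_b;\partial_0E_b,\partial_1E_b)$; either end may be empty. Let $\rho$ be a local system of complex lines on $E$ with finite monodromy group $G$, possibly trivial. We assume that $H_*(E_b,\partial_0E_b;\rho)$ is zero or, more generally, is a constant local system on $B$. In the second case a basis of it is counted as a set of extra critical points lying above all the others (Subsection 4.1).

Let $f\colon E\to[0,1]$ be a generic oriented fibrewise generalized Morse function. Thus each $f_b$ has only non-degenerate and birth-death critical points. The construction of Igusa and Klein gives a class $\tau_k(f)\in H^{2k}(B;\mathbb R)$. If $f$ is framed, this is by definition the higher torsion $\tau_k(E;\rho)$. By the Framing Principle [I05], the two classes agree for every $f$ when $k$ is odd. For even $k$ they differ by an explicit characteristic class of the negative eigenspaces of $f$.

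A *coincidence* is a quadruple $(b,q,c,d)$ with $c>d$ such that the set
$$S=\{\text{critical points of } f_b \text{ of index } q \text{ on the level } c\}\ \sqcup\ \{\text{those of index } q-1 \text{ on the level } d\}$$
has $2k+2$ elements. This imposes $2k$ conditions on $b$, so there are finitely many coincidences. We call such a point $b$ a *vertex*, and write $N(f)$ for the number of vertices.

Put $E_b^t=\{f_b\le t\}$ and take homology with coefficients in $\rho$. The *Bruhat subspace* $W\subset\mathbb C^S$ of a coincidence is the image of
$$H_q(E_b^{c+\varepsilon},E_b^{d+\varepsilon})\longrightarrow H_q(E_b^{c+\varepsilon},E_b^{c-\varepsilon})\oplus H_{q-1}(E_b^{d+\varepsilon},E_b^{d-\varepsilon})=\mathbb C^S .$$
For $X\in\mathbb R^S$ let $h_X$ be the restriction of $\sum_i e^{X_i}|\xi_i|^2$ to $W$, and set
$$\mathcal L_k(W)=\frac1{2\,i^k(2k+1)!}\int_{\mathbb R^S/\mathbb R\cdot\mathbf 1}\operatorname{tr}\big(h_X^{-1}dh_X\big)^{2k+1}.$$
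The domain is oriented by the local diffeomorphism from $B\times\mathbb R$ that sends $(b',s)$ to the critical values of the points of $S$, with $s$ added to the upper ones. The number $\mathcal L_k(W)$ vanishes unless $\dim W=k+1$. In that dimension it is, up to a constant factor, Goncharov's Grassmannian polylogarithm of weight $k+1$ [Gon].

*0.3. The formula.* Our main result is the following. The normalization of $\tau_k$ is fixed in Subsection 3.1.

**Theorem A.** *One has*
$$\langle\tau_k(f),[B]\rangle=\sum_{(b,q,c,d)}(-1)^q\,\mathcal L_k(W),$$
*where the sum runs over all coincidences. Each vertex $b$ contributes at most one non-zero term. The non-zero Plücker coordinates of $W$ are signed products of Bruhat numbers of the strong Morse functions $f_{b'}$ with $b'$ close to $b$.*

So the Cerf diagram, the Barannikov pairs and the Bruhat numbers determine the higher torsion. For $k=1$ the formula is a sum of Bloch–Wigner dilogarithms $\pm D(z)$ over triple crossings and simultaneous double crossings, where $z$ is a monomial in Bruhat numbers, up to sign.

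The result of [PT] corresponds to $k=0$. There a bar with Bruhat number $\lambda$ gives the line spanned by $(1,\lambda)$, and $\log|\lambda|$ takes the place of the polylogarithm.

*0.4. Morse inequalities for families.* The terms of the formula are uniformly bounded. This gives the next statement.

**Theorem B.** *There is a constant $v_k$, depending only on $k$, such that*
$$|\langle\tau_k(f),[B]\rangle|\le v_k\,N(f).$$
*One may take for $v_1$ the volume $1.0149\ldots$ of the regular ideal tetrahedron.*

The constant does not involve the fibre, the number of critical points or the size of the incidence coefficients. The order of growth in this bound is the correct one.

**Corollary C.** *Let $B=S^{2k}$, let the fibres have dimension at least $2k$, and suppose $\tau=\langle\tau_k(E;\rho),[B]\rangle\ne0$. Let $\mu(n)$ be the least number of vertices of a generic framed function on the pull-back of $E$ by a map of degree $n\geq1$. Then*
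$$n\,|\tau|/v_k\le\mu(n)\le n\,\mu(1).$$

For example, Hatcher's disc bundles over $S^{4j}$ are fibrewise homeomorphic to products and have $\tau_{2j}\neq0$ (see [I02, GIO]). Hence Bruhat numbers over $\mathbb Q$ detect these exotic smooth structures. Framed functions on their multiples need linearly many vertices, while the product bundle needs none.

Three restrictions remain. The monodromy is finite, the singularities are at worst birth-death, and we compute real classes rather than classes in integral $K$-theory.

*0.5. Related work.* Igusa [I93] and Igusa–Klein [IK] gave a dilogarithm formula in degree two in terms of pictures, that is, patterns of handle slides. The book [I02] has an integral formula in all degrees, which also uses handle slides. Casals [Cas] identified products of Bruhat numbers along certain paths of functions with minors and cluster variables; Proposition 4.2 is of the same nature. Higher torsion of Legendrians is studied in [AIS]. I know of no earlier formula for higher torsion in terms of barcodes and Bruhat numbers.

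The integral of Section 2 is a variant of the finite-dimensional torsion form of Bismut and Lott [BL]. Rescaling the metric by $e^{Tf}$ is Witten's deformation, applied to such forms by Goette [Goe]. Integration over torus orbits in Grassmannians goes back to Gelfand and MacPherson [GM], and convergence of closely related integrals was proved by Brown [Br]. Precedents for Theorem B are Kazarian's formulas for the Euler number of a circle bundle [Kaz] and Gromov's bounds on self-intersections of the set of critical values in terms of simplicial volume [Gr].

*0.6. Organization of the paper.* Section 1 is linear algebra. Section 2 applies it to families of complexes, and Section 3 compares the outcome with higher torsion. Section 4 turns to Morse functions and proves the statements above. The steps of a construction are enclosed between $\triangleright$ and $\triangleleft$.

## 1. Weighted subspaces

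Here we study one differential form attached to a subspace of a coordinate space. Throughout the paper $m=2k+1$.

*1.1. The Kamber–Tondeur form.* For a smooth family $h$ of positive definite Hermitian forms on a fixed vector space, put
$$\Omega(h)=\frac{1}{2\,i^k\,m!}\operatorname{tr}(h^{-1}dh)^m .$$
This is a closed real $m$-form on the space of parameters, independent of the choice of a basis. It has three elementary properties.

1. It is additive under orthogonal direct sums.
2. One has $\Omega(\varphi h)=\Omega(h)$ for a positive function $\varphi$, because $\operatorname{tr}(h^{-1}dh)^{2k}=0$. In particular $\Omega$ vanishes on lines, and on families that are diagonal in a constant basis.
3. Suppose that at some point, in the norms given by $h$, one has $\|dh\|\le R$ and $\|h'-h\|,\|dh'-dh\|\le\epsilon\le\frac12$. Then $\|h'^{-1}dh'-h^{-1}dh\|\le2\epsilon(1+R)$, and so
$$|\Omega(h')-\Omega(h)|\le C\epsilon(1+R)^m.\tag{1}$$

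The hypotheses of (1) survive restriction to a subspace. They also survive adding to both $h$ and $h'$ the same family $h''$ with $\|dh''\|\le R$ in its own norm.

*1.2. Gaps between weights.* Let $I$ be a finite set and $W\subset\mathbb C^I$ a subspace. For $X\in\mathbb R^I$ put $h_X=\sum e^{X_i}|\xi_i|^2$ and $\Omega_W=\Omega(h_X|_W)$. This is a bounded form on $\mathbb R^I$. By property 2 it descends to $\mathbb R^I/\mathbb R\cdot\mathbf1$, so it vanishes if $|I|\le m$.

**Lemma 1.1.** *Let $u$ be an automorphism of $\mathbb C^I$ whose diagonal entries have modulus one. Suppose $X_j-X_i\ge r>0$ whenever $i\ne j$ and $u_{ij}\neq0$. Then $|\Omega_{uW}-\Omega_W|\le C(u)e^{-r/2}$ at $X$.*

*Proof.* The form $\Omega_{uW}$ is that of the family $h_X\circ u$ on $W$. In $h_X$-orthonormal coordinates the entries of $u$ are $e^{(X_i-X_j)/2}u_{ij}$. Therefore, for every $i$,
$$e^{X_i}|(u\xi)_i|^2-e^{X_i}|\xi_i|^2=O(e^{-r/2})\,h_X(\xi).$$
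These differences are the partial derivatives of $h_X\circ u-h_X$, and their sum is $h_X\circ u-h_X$ itself. For large $r$ apply (1). For bounded $r$ use the boundedness of both forms. ∎

**Construction 1.2.** Given a partition of $I$ into ordered blocks $I_1<\dots<I_p$, we define the graded pieces $W_t\subset\mathbb C^{I_t}$ of $W$.

$\triangleright$ Take the vectors of $W$ that vanish on all blocks above $I_t$, and project them to $\mathbb C^{I_t}$. $\triangleleft$

Lifting a basis of each $W_t$ to $W$ shows that $W=u(\bigoplus W_t)$ for a block unitriangular $u$. Hence, wherever the weights in each block exceed those in the earlier blocks by at least $r$,
$$\Omega_W=\sum_t\Omega_{W_t}+O(e^{-r/2}).\tag{2}$$

*1.3. The polylogarithm.* Now let $W\subset\mathbb C^S$ with $|S|=m+1$, so that $\mathcal L_k(W)=\int\Omega_W$. We call $W$ *split* if it is a direct sum of subspaces of $\mathbb C^{S'}$ and $\mathbb C^{S''}$, for a partition of $S$ into two non-empty parts.

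**Proposition 1.3.**

(a) *The integral $\int|\Omega_W|$ is bounded by a constant depending only on $k$.*

(b) *$\mathcal L_k(W)$ is invariant under rescaling of the coordinates. It vanishes if $W$ is split or if $\dim W\ne k+1$.*

(c) *For $k=1$ and $\dim W=2$ it equals $\pm D(z)$, where $z$ is the cross-ratio of the four coordinate functionals on $W$. It is zero if one of them vanishes or two are proportional.*

*Proof.* Let $\Pi$ be the orthogonal projection onto $e^{X/2}W$. Write $S=\{0,\dots,m\}$ and normalize $X_0=0$. In orthonormal coordinates $h^{-1}dh=\Pi\operatorname{diag}(dX)\,\Pi$, whence
$$\Omega_W=\frac1{2\,i^km!}\sum_{\pi\in\mathfrak S_m}\operatorname{sgn}\pi\;\Pi_{\pi(1)\pi(2)}\cdots\Pi_{\pi(m)\pi(1)}\;dX_1\wedge\dots\wedge dX_m.\tag{3}$$

(a) Let $\epsilon(X)$ be the minimum, over partitions $S=S'\sqcup S''$ into non-empty parts, of $\max_{i\in S',j\in S''}|\Pi_{ij}|$. Changing which element is called $0$ is a unimodular change of coordinates. So at a given point we may assume that $\{1,\dots,m\}$ meets both parts of a minimizing partition. Every cyclic product in (3) then passes between the parts at least twice. Since $|\Pi_{ij}|\le1$, the density of $\Omega_W$ is at most $\epsilon^2$.

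Let $p_J$ be the Plücker coordinates of $e^{X/2}W$. For $i\ne j$ one has
$$\Pi_{ij}=\sum_A\pm\, p_{A\cup i}\,\bar p_{A\cup j}\big/\|p\|^2,$$
where $A$ runs over subsets of $S\setminus\{i,j\}$. Use the inequality $xy/(x^2+y^2)\le\min(x/y,y/x)$. It shows that each non-zero term has modulus at most $\exp(-\frac12|X_i-X_j-a_{ijA}|)$, where $a_{ijA}$ does not depend on $X$.

If $\epsilon>0$, the graph on $S$ with edges $\{|\Pi_{ij}|\ge\epsilon\}$ is connected. So there are a spanning tree, and a set $A$ for each of its edges, such that
$$\epsilon^2\le4^m\exp\Big(-\max_{\text{edges }ij}|X_i-X_j-a_{ijA}|\Big).$$
The differences $X_i-X_j$ along a spanning tree are unimodular coordinates. Hence the integral of the right side is $8^m m!$, whatever the constants $a_{ijA}$ are. The number of choices of the tree and of the sets $A$ is bounded in terms of $m$. Summing over these choices proves (a).

(b) Rescaling the coordinates translates $X$. If $W$ is split, then $\Omega_W$ is a sum of two forms attached to sets with at most $m$ elements, so it vanishes. If $\dim W\le k$, then $(h^{-1}dh)^{2k}=0$ by the Amitsur–Levitzki identity. Finally, (3) contains only off-diagonal entries, so it merely changes sign when $\Pi$ is replaced by $1-\Pi$. This settles the case $\dim W\ge k+2$.

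(c) Positive forms on $W$ up to scale make up the projective model of hyperbolic 3-space, and $\Omega$ is its volume form. The forms $h_X$ sweep out the ideal tetrahedron with vertices $|\xi_i|^2$. ∎

We put $v_k=\sup_W|\mathcal L_k(W)|$, which is finite by (a).

*1.4. Concentration.* Let $Y$ be a compact oriented $m$-manifold with corners. We call a smooth map $X\colon Y\to\mathbb R^I$ *generic* if two conditions hold at every $y\in Y$.

- Each level set of the function $X(y)\colon I\to\mathbb R$ has at most $m+1$ elements.
- If a level set $S$ has $m+1$ elements, then $y$ is an interior point and $X_S\colon Y\to\mathbb R^S/\mathbb R\cdot\mathbf1$ is a local diffeomorphism at $y$.

There are finitely many pairs $(y,S)$ as in the second condition. For each of them let $W_S$ be the graded piece of $W$ on $S$, taken for the partition of $I$ into the level sets of $X(y)$. Orient $\mathbb R^S/\mathbb R\cdot\mathbf1$ by $X_S$.

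**Lemma 1.4.** *For generic $X$,*
$$\lim_{T\to\infty}\int_Y(TX)^*\Omega_W=\sum_{(y,S)}\mathcal L_k(W_S).$$

*Proof.* Each point $y$ has a neighbourhood on which distinct level sets of $X(y)$ stay $\delta$ apart, for some $\delta>0$, and on which $X_S$ is an embedding for every level set $S$ of size $m+1$. Choose a finite cover by such neighbourhoods and a subordinate partition of unity. A point with a level set of size $m+1$ lies only in the neighbourhood centred at it.

By (2), on each neighbourhood
$$(TX)^*\Omega_W=\sum_t(TX)^*\Omega_{W_t}+O(T^me^{-\delta T/2}).$$
Blocks of size at most $m$ contribute zero. For a block $S$ of size $m+1$ use $TX_S$ as a coordinate. The cut-off function then tends pointwise to $1$ on $\mathbb R^S/\mathbb R\cdot\mathbf 1$. By Proposition 1.3(a) and dominated convergence, the contribution tends to $\mathcal L_k(W_S)$. ∎

## 2. Enhanced complexes in families

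We now apply Section 1 to the graphs of differentials. The outcome is an asymptotic cocycle that does not see handle slides.

*2.1. An integral attached to a based complex.* Let $P=\bigsqcup P_q$ be a finite graded set and $\partial$ an acyclic differential on $\mathbb C^P$. Let $\Gamma_q\subset\mathbb C^{P_q\sqcup P_{q-1}}$ be the graph of $\partial_q$. For $w\in\mathbb R^P$ and $s\in\mathbb R$, denote by $X(w,s)$ the weights $w_x+s$ on $P_q$ and $w_y$ on $P_{q-1}$. Given a compact oriented $2k$-manifold with corners $Y$ and a smooth map $w\colon Y\to\mathbb R^P$, put
$$\theta_T(Y;\partial,w)=\sum_q(-1)^q\int_{Y\times\mathbb R}X(Tw,s)^*\Omega_{\Gamma_q}.$$

To see that this converges, let $a=1+\max|w_x-w_y|$. For $|s|\ge aT$ the two groups of weights are separated by a gap $r\geq|s|-(a-1)T$. By (2),
$$\Omega_{\Gamma_q}=\begin{cases}O(e^{-r/2}),&s\ge aT,\\ \Omega_{\ker\partial_q}+\Omega_{\operatorname{im}\partial_q}+O(e^{-r/2}),&s\le-aT.\end{cases}\tag{4}$$
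The main term has no $ds$-component. So the integral converges, and the region $|s|\ge aT$ contributes $o(1)$ as $T\to\infty$.

An *elementary pair* is a complex with two generators $x,y$ and $\partial x=\lambda y$, $\lambda\neq0$.

**Lemma 2.1.**

(a) *$\theta_T$ is additive under direct sums of complexes and vanishes on elementary pairs.*

(b) *If $w$ is defined on a compact oriented $(2k+1)$-manifold with corners, then the sum of $\theta_T$ over its boundary faces is zero.*

(c) *Let $u$ be a graded automorphism of $\mathbb C^P$ with $|u_{xx}|=1$. Suppose that $w_y<w_x$ on $Y$ whenever $y\neq x$ and $u_{yx}\ne0$. Then $\theta_T(Y;u\partial u^{-1},w)-\theta_T(Y;\partial,w)\to0$.*

*Proof.* Part (a) follows from properties 1 and 2 of $\Omega$.

For (b), apply Stokes' formula on the product of the manifold with $[-R,R]$ and let $R\to\infty$. By (4) the sum in question is, up to sign, the integral of the pull-back of
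$$\sum_q(-1)^q\big(\Omega_{\ker\partial_q}+\Omega_{\operatorname{im}\partial_q}\big).$$
This form is zero because $\ker\partial_q=\operatorname{im}\partial_{q+1}$.

For (c), the new graph is $u\Gamma_q$. By Lemma 1.1 the two integrands differ by $O(T^{2k}e^{-\delta T/2})$ for some $\delta>0$. Only the region $|s|\le aT$ matters, so the difference of the integrals tends to zero. ∎

*2.2. Forgetting handle slides.* We define a category $\mathcal W$. An object is a finite graded poset $P$ with an acyclic differential $\partial$ on $\mathbb C^P$ that sends each generator to a combination of smaller ones. The differential is considered up to *triangular conjugation*, that is, conjugation by graded automorphisms which are triangular for the order and have diagonal entries of modulus one.

A morphism $(P,\partial)\to(P',\partial')$ is an injection $P\to P'$ preserving degree and order, such that $\partial'$ is triangularly conjugate to the direct sum of $\partial$ and some elementary pairs. The order on $P'$ may contain new relations between elements of $P$.

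Let $K$ be a finite $\Delta$-complex with a simplicial map to the nerve of $\mathcal W$. For a simplex $\sigma$, let $(P_\sigma,\partial_\sigma)$ be the object at its first vertex, with a chosen representative of the differential. Every face $\sigma'$ of $\sigma$ comes with a morphism $P_\sigma\to P_{\sigma'}$.

**Definition 2.2.** A *system of heights* is a collection of smooth maps $w^\sigma\colon\sigma\to\mathbb R^{P_\sigma}$ such that

1. $w^\sigma_y<w^\sigma_x$ on the closed simplex whenever $y<x$;
2. for each face $\sigma'$, the maps $w^\sigma$ and $w^{\sigma'}$ agree on $\sigma'$ in the coordinates from $P_\sigma$.

Such systems exist. Choose a strictly increasing function on the poset of each object of $\mathcal W$, and interpolate linearly on each simplex. We call these the *linear heights*. For a real $2k$-cycle $z=\sum z_\sigma\sigma$ in $K$, put
$$\theta_T(z,w)=\sum_\sigma z_\sigma\,\theta_T(\sigma;\partial_\sigma,w^\sigma).$$

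**Proposition 2.3.** *Up to a term tending to zero as $T\to\infty$, the quantity $\theta_T(z,w)$ depends only on the class of $z$ in $H_{2k}(|\mathcal W|;\mathbb R)$.*

*Proof.* By Lemma 2.1(a) and (c), the integral over a face $\sigma'$ of $\sigma$ may be computed with either $\partial_\sigma$ or $\partial_{\sigma'}$, at the cost of $o(1)$. The same holds for $\sigma'\times[0,1]$.

Join two systems of heights by a segment and apply Lemma 2.1(b) to each prism $\sigma\times[0,1]$. Since $z$ is a cycle, the side faces cancel up to $o(1)$. So we may use the linear heights.

These are defined on the whole nerve and turn $\theta_T$ into a cochain on it. By Lemma 2.1(b), the coboundary of this cochain tends to zero on each simplex. The statement follows. ∎

## 3. Higher torsion

In this section we identify the limit of $\theta_T$ with the universal torsion class.

*3.1. Recollection.* We use the following published results. They are summarized in [I11, §3].

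The Volodin category $\mathcal V_n$ has as objects the pairs $(g,\prec)$, where $g\in GL_n(\mathbb C)$ and $\prec$ is a partial order on $\{1,\dots,n\}$. There is a morphism $(g,\prec)\to(g',\prec')$ when $\prec'$ contains $\prec$ and $g^{-1}g'$ is unitriangular for $\prec'$. The group $GL_n(\mathbb C)$ acts freely on $\mathcal V_n$; call the quotient $\mathcal X_n$. It carries a flat bundle of rank $n$, trivialized over $\mathcal V_n$.

In the limit $n\to\infty$ the space $|\mathcal X|$ is acyclic, and $|\mathcal V|$ is the loop space of $BGL(\mathbb C)^+$ [Su]. The homology suspension is the composite
$$\Sigma\colon H_{2k}(|\mathcal V|)\cong H_{2k+1}(|\mathcal X|,|\mathcal V|)\longrightarrow H_{2k+1}(BGL(\mathbb C),\mathrm{pt}).$$
Let $\beta_k\in H^{2k+1}(BGL(\mathbb C);\mathbb R)$ be the Borel class. On a flat bundle it is represented by $\Omega(h)$, for any Hermitian metric $h$.

The Whitehead space $\mathrm{Wh}=|\mathcal Wh^h_\bullet(\mathbb C,G)|$ is the realization of a simplicial category. An object of simplicial degree $p$ is a graded poset with a triangular twisting cochain. This consists of $p+1$ acyclic differentials, unitriangular isomorphisms between them, and higher homotopies. Morphisms change the order by inclusion, multiply generators by elements of $G$, and remove elementary pairs. Forgetting the isomorphisms and the higher homotopies gives a map $\mathrm{Wh}\to|\mathcal W|$.

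One maps $|\mathcal V|$ to $\mathrm{Wh}$ by regarding $g$ as a complex in degrees $1$ and $0$. The generators of degree $1$ are ordered by $\prec$ and lie above those of degree $0$.

**Theorem (Igusa–Klein;** [I02, §5.6], [I11, Theorem 3.5 and Remark 3.6]**).** *The space $\mathrm{Wh}$ is the homotopy fibre of $\Omega^\infty\Sigma^\infty(BG_+)\to\mathbb Z\times BGL(\mathbb C)^+$. For finite $G$ the map $|\mathcal V|\to\mathrm{Wh}$ is onto on $\pi_0$ and is a rational equivalence on each component.*

In particular this map is onto in real homology. The universal torsion $\tau_k\in H^{2k}(\mathrm{Wh};\mathbb R)$ is the class given by the Borel regulator: its pull-back to $|\mathcal V|$ is $\beta_k\circ\Sigma$. This is our normalization. Other conventions differ from it by a non-zero factor depending only on $k$.

*3.2. Comparison.*

**Theorem 3.1.** *Let $\eta\in H_{2k}(\mathrm{Wh};\mathbb R)$. Let $z$ be a cycle with a system of heights $w$, representing the image of $\eta$ in $|\mathcal W|$. Then*
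$$\lim_{T\to\infty}\theta_T(z,w)=\langle\tau_k,\eta\rangle .$$

*Proof.* By Proposition 2.3 and the theorem above, we may assume that $z$ comes from $\mathcal V_n$, and we may choose the heights as we like. For large $n$ the image of $z$ in $\mathcal X_n$ is a boundary. So there are finite simplicial complexes $K_0\subset K$, a simplicial map from $K$ to the nerve of $\mathcal X_n$ lifted to $\mathcal V_n$ over $K_0$, and a chain $y$ in $K$ whose boundary is the cycle $z$ in $K_0$. After barycentric subdivision we may label the vertices by positive integers that increase along each simplex.

Each vertex $v$ carries an order $\prec_v$ and a flat frame $e^v$ of the flat bundle over its star. For $v<v'$ in one simplex, $\prec_{v'}$ contains $\prec_v$, and the two frames differ by a $\prec_{v'}$-unitriangular matrix. Over $K_0$ the bundle is $\mathbb C^n$, and $e^v$ consists of the columns of the matrix at $v$.

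*Heights.* Choose $\alpha^v\in\mathbb R^n$ with $\alpha^v_j-\alpha^v_i\ge1$ whenever $i\prec_vj$. In barycentric coordinates put
$$w(t)=\sum_v t_vM^v\alpha^v,\qquad \epsilon=\frac1{2\dim K+2}.$$
If $t_v\ge\epsilon$ and $i\prec_vj$, the later vertices contribute non-negatively to $w_j-w_i$. Therefore
$$w_j-w_i\ge\epsilon M^v-CM^{v-1}\ge1\tag{5}$$
once $M$ is large. We use $w$ as the heights of the generators of degree $1$. All generators of degree $0$ get the same constant height, below the values of $w$.

Let $h^v_T$ be the metric in which $e^v$ is orthogonal and $|e^v_j|^2=e^{Tw_j}$. Let $h^0$ be the standard metric on $\mathbb C^n$. Only the term $q=1$ of $\theta_T$ is non-zero. After a shift of $s$, for a $2k$-simplex $\sigma\subset K_0$ with first vertex $v_0$ we get
$$\theta_T(\sigma;\partial_\sigma,w)=-\int_{\sigma\times\mathbb R}\Omega(e^sh_T^{v_0}+h^0).\tag{6}$$

*A global metric.* Take a partition of unity $\psi_v$, smooth on each simplex, with $\psi_v$ supported in $\{t_v\ge\epsilon\}$. Put $h_T=\sum_v\psi_vh^v_T$.

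Consider a simplex with first vertex $v_0$. There $\|dh_T^{v_0}\|=O(T)$. By (5) and the computation in Lemma 1.1, the difference $h_T-h_T^{v_0}$ and its derivative are $O(Te^{-T/2})$ in the norm of $h_T^{v_0}$. The family $h_T^{v_0}$ is diagonal in a flat frame, so $\Omega(h_T^{v_0})=0$. Now (1) gives
$$\int_y\Omega(h_T)\to0.\tag{7}$$

The same estimate allows us to replace $h_T^{v_0}$ by $h_T$ in (6), at the cost of $o(1)$. Indeed, choose $a$ such that both metrics lie between $e^{-(a-1)T}h^0$ and $e^{(a-1)T}h^0$. For $|s|\le aT$ the two integrands differ by $O(T^{m+1}e^{-T/2})$. For $|s|\geq aT$ one of the two summands dominates the other, and (1) bounds the $ds$-component of each integrand by $O(T^{m+1}e^{(a-1)T-|s|})$.

*Evaluation.* The metrics $(e^sh_T+h^0)/(e^s+1)$ form a homotopy over $K_0$ from the constant metric $h^0$ to $h_T$. Hence, for every $T$,
$$\langle\beta_k,\Sigma z\rangle=\int_y\Omega(h_T)-\int_{z\times\mathbb R}\Omega(e^sh_T+h^0).$$
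By (6) and (7) the right side is $\theta_T(z,w)+o(1)$. The left side is $\langle\tau_k,\eta\rangle$. ∎

## 4. Morse theory

We return to the bundle and the function of Subsection 0.2.

*4.1. Setup.* Let $C^b$ be a Morse complex of $f_b$ with coefficients in $\rho$. Its basis is given by the critical points, each with an orientation and a unit vector in the fibre of $\rho$. Near a given point $b$ we extend these choices by continuity.

If the homology is non-zero, we follow [I11, §4] and replace $C^b$ by the mapping cone of a chain map $H_*\to C^b$ inducing the identity. The new generators form a fixed basis of $H_*$, shifted up by one degree. We place them at distinct generic constant heights above $1$, compatibly with their order in that construction, and count them as critical points. Their Barannikov pairs and Bruhat numbers are those of the cone. Thus $C^b$ is always acyclic.

The word *generic* has the following meaning. For arbitrary $b,q,c,d$, form the set $S$ of Subsection 0.2 out of the non-degenerate critical points. We require that $|S|\le2k+2$, with equality for finitely many pairs $(b,S)$. In each case of equality we require that:

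- $f_b$ is Morse, $c\ne d$, and both parts of $S$ are non-empty;
- the $2k$ equalities between critical values hold transversally at $b$;
- there are no other equalities between critical values of $f_b$, and no other two critical levels differ by $c-d$.

A small perturbation achieves this, by multijet transversality. For finiteness, note that two points of $S$ can merge only at a birth-death point. This forces $c=d$ and has codimension at least $2k+1$.

The torsion $\tau_k(f)$ is the pull-back of $\tau_k$ under a map $C(f)\colon B\to\mathrm{Wh}$, constructed in [I02] and [I05, §2]. We need only the following features of that construction.

- It uses a sufficiently fine generic triangulation of $B$. To a simplex $\sigma$ it assigns the poset $P_\sigma$ of sheets of critical points that are non-degenerate over all of $\sigma$.
- The relation $y<x$ implies $f(y)<f(x)$ over $\sigma$.
- Passing to a face refines the order and adds elementary pairs.
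- If $\sigma$ misses the birth-death set, its complex is the Morse complex $C^b$, $b\in\sigma$, up to a change of basis that is triangular for the critical values.

So the composite $B\to|\mathcal W|$ is simplicial on the barycentric subdivision, with larger simplices preceding their faces. *The critical values of $f$ form a system of heights for it.*

*4.2. Bruhat subspaces.* Write $C^{\le t}$ for the span of the critical points on levels at most $t$, and $x_t$ for the component of a chain $x$ on the level $t$. In terms of $C^b$, the subspace of Subsection 0.2 is
$$W=\{(x_c,(\partial x)_d)\ :\ x\in C_q^{\le c},\ \partial x\in C_{q-1}^{\le d}\}.\tag{8}$$
We take (8) as the definition when generators of the cone are involved. It is the graded piece of $\Gamma_q$ on $S$ for the weights $X(w,d-c)$, where $w$ is the vector of critical values. If $c\le d$, formula (8) gives a split subspace, because $\partial$ strictly lowers the level.

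**Proposition 4.1.** *At each vertex, at most one coincidence has $\mathcal L_k(W)\ne0$.*

*Proof.* If both parts of $S$ have at least two elements, there is only one coincidence at $b$. Otherwise $f_b$ has $2k+1$ critical points of some index $q$ on one level $c$. Every coincidence at $b$ then consists of these points and one more, on some level $t$. Let $V$ be the span of the $2k+1$ points, and put
$$F_t=\{(\partial y)_c:\ y\in C_{q+1}^{\le t},\ \partial y\in C^{\le c}\}\quad(t>c),$$
$$F_t=\{x_c:\ x\in C_q^{\le c},\ \partial x\in C^{\le t}\}\quad(t<c).$$
Both families increase with $t$. Every member of the first lies in every member of the second, since boundaries are cycles. Together they form one chain of subspaces of $V$.

For the coincidence with extra point on the level $t$, the subspace $W\subset V\oplus\mathbb C$ projects onto $F_t$ and meets $V$ in $F_{t-\varepsilon}$. Suppose $\mathcal L_k(W)\ne0$. Then $W$ is not split and has dimension $k+1$, by Proposition 1.3(b). So the projection is injective and $W\not\subset V$. Thus the chain jumps from dimension $k$ to dimension $k+1$ at $t$, which happens at most once. ∎

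Next we express $W$ through Bruhat numbers. Recall from [PT] that the Morse complex of a strong Morse function has a *Barannikov basis*. It is obtained from the basis of critical points by a unitriangular change. In it $\partial x=\lambda y$ for each pair $(x,y)$ with Bruhat number $\lambda$, and $\partial$ kills the other generators. The *length* of a pair is the difference of its two critical values.

Fix a coincidence $(b,q,c,d)$. Take $b'$ close to $b$ with $f_{b'}$ strong. Take $\ell$ close to $c-d$ and different from all differences of critical values of $f_{b'}$. Call a pair of $f_{b'}$ *active* if its upper point has index $q$ and its length is less than $\ell$. Let $\Lambda(b',\ell)$ be the product of the Bruhat numbers of the active pairs. Let $J(b',\ell)\subset S$ consist of the points of index $q$ that belong to no active pair and the points of index $q-1$ that belong to one.

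**Proposition 4.2.** *Up to a common factor, the Plücker coordinate of $W$ with label $J(b',\ell)$ is $\pm\Lambda(b',\ell)$, with a sign determined by the pairing. Every non-zero Plücker coordinate arises in this way.*

*Proof.* The complex $C^b$ is also a Morse complex of $f_{b'}$. The Plücker vector of $\Gamma_q$ is
$$\gamma=\bigwedge_{x\in P_q}(x+\partial x).$$
It may equally be computed in a Barannikov basis of $f_{b'}$, since the change of basis has determinant one.

Give the generators the weights $X(w(b'),-\ell)$, and give a monomial the sum of the weights of its factors. In a factor $x+\lambda y$, the term $\lambda y$ is the heavier one exactly when the pair is active. A unitriangular change of basis does not alter the heaviest monomial. So the heaviest monomial of $\gamma$ has coefficient $\pm\Lambda(b',\ell)$, and its label meets $S$ in $J(b',\ell)$. The sign is that of the permutation which sorts its factors.

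Now use the weights $X(w(b),d-c)$. Their only multiple level set is $S$. So the heaviest component of $\gamma$ is a non-zero multiple of the Plücker vector of $W$, wedged with a fixed monomial in generators outside $S$. For nearby weights the heaviest monomial of $\gamma$ belongs to this component. This proves the first claim.

By transversality, $(b',\ell)$ realizes every small perturbation of the weights on $S$, modulo constants. A given non-zero coordinate becomes the heaviest one when the elements of its label are moved above the rest of $S$. This proves the second claim. ∎

*4.3. Proof of Theorem A.* Choose the triangulation so that the finitely many points $b$ with $|S|=2k+2$ are interior to top-dimensional simplices of the barycentric subdivision. Arrange also that the original simplices containing them miss the birth-death set. Let $z$ be the fundamental cycle of the subdivision, and let $w$ be the system of critical values. By Theorem 3.1,
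$$\langle\tau_k(f),[B]\rangle=\lim_{T\to\infty}\theta_T(z,w).$$

On a simplex $\sigma$, discard the region $|s|\ge aT$ and substitute $s=Tr$. The map $(b,r)\mapsto X(w(b),r)$ on $\sigma\times[-a,a]$ is generic in the sense of Subsection 1.4. Its level sets of size $m+1$ are the sets $S$ with $2k+2$ elements, and they occur at $r=d-c$.

By Lemma 1.4 and formula (8), the limit is $\sum(-1)^q\mathcal L_k(W)$, with the orientations of Subsection 0.2. The terms with $c\le d$ are split and vanish, so only coincidences remain. The other two assertions are Propositions 4.1 and 4.2. ∎

*4.4. Proofs of Theorem B and Corollary C.* The sum in Theorem A has at most $N(f)$ non-zero terms, each of modulus at most $v_k$. By Proposition 1.3(c), $v_1$ is the maximal volume of an ideal tetrahedron. This proves Theorem B.

The lower bound in Corollary C follows, since the torsion of the pull-back is $n\tau$. For the upper bound, note that framed functions exist under our assumption on the dimension [I87]. Take a generic one with $\mu(1)$ vertices, and a ball $U\subset S^{2k}$ over which it is a strong Morse function.

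Choose a smooth map of degree $n$ that sends each of $n$ disjoint balls diffeomorphically onto the complement of a smaller ball inside $U$, and sends everything else into $U$. The pulled back function is framed and generic. It has exactly $n\mu(1)$ vertices. ∎

*4.5. An example.* The formula can be checked against a known value. Let $E$ be an oriented circle bundle over a surface, with Euler number $e$. Let $\rho$ have holonomy $\zeta\ne1$ along the fibre, and consider a coincidence.

If some critical value lies outside $[d,c]$, then (8) is computed on a union of intervals. There $\rho$ is trivial, so $W$ is real after rescaling and $\mathcal L_1(W)=0$.

Otherwise $S$ consists of the global maxima and the global minima. Unless there are two of each and they alternate around the circle, either $\dim W\neq2$ or two coordinates on $W$ are proportional. In the alternating case the four coordinates are, up to scale,
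$$t_1,\qquad t_2,\qquad t_1-t_2,\qquad t_2-\zeta t_1,$$
so the contribution is $\pm D(\zeta)$.

Away from these alternating points, the arc of the fibre that leads from the global maxima to the global minima defines a section up to homotopy. This section has index $\pm1$ at each alternating point, and the indices add up to $e$. Thus Theorem A gives $\pm e\,D(\zeta)$, in agreement with Igusa's computation for circle bundles [I02, I05].
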